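\documentclass[11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{lemma}{Lemma}
\numberwithin{lemma}{section}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{theorem}[lemma]{Theorem}

\newcommand{\BH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\AH}{AH}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\tr}{tr}

\title{Components and path components in the space of\\ framed hyperbolic $n$-manifolds}
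\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Zevenbergen showed that the space $\cH^3_\infty$ of framed infinite volume hyperbolic $3$-manifolds is connected but not path connected. We settle both questions in all higher dimensions: for $n\geq4$, the space $\cH^n_\infty$ has infinitely many connected components. These come from closed hyperbolic $n$-manifolds with an infinite cyclic cover whose fundamental group is finitely generated and infinitesimally rigid. For all $n\geq 3$ there are continuum many path components, and the fundamental group is constant on each of them except that of $\BH^n$. In dimension three, the framings of a generic manifold form a dense path component, so every path component is meager.
\end{abstract}

\section{Introduction}

This paper concerns the space $\cH^n$ of complete oriented connected framed hyperbolic $n$-manifolds with the geometric topology, and its subspace $\cH^n_\infty$ of manifolds of infinite volume. Holonomy identifies $\cH^n$ with the Chabauty space $\cD^n$ of torsion free discrete subgroups of $G=\Isom^+(\BH^n)$. The framings of a fixed manifold $M$ form a path connected set $\ell(M)$, the \textit{leaf} of $M$, which corresponds to a conjugacy class in $\cD^n$.

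Zevenbergen \cite{Z1} deduced from the density theorem for Kleinian groups that $\cH^3_\infty$ is connected, and he constructed a dense leaf. He also proved that $\cH^3_\infty$ is not path connected: if $M$ is glued from copies of one acylindrical manifold in the pattern of an infinite vertex transitive graph, then $\ell(M)$ is a path component. Our first theorem answers the two connectivity questions for every $n\geq3$.

\begin{introtheorem}\label{A}
Let $n\geq3$.
\begin{enumerate}
\item $\cH^n_\infty$ is connected if and only if $n=3$. For $n\geq4$ it has infinitely many connected components.
\item $\cH^n_\infty$ has $2^{\aleph_0}$ path components.
\end{enumerate}
\end{introtheorem}

The case $n=3$ of (1) is Zevenbergen's theorem, and the case $n=3$ of (2) can also be extracted from his examples. The components in higher dimensions come from the following rigidity theorem.

\begin{introtheorem}\label{B}
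For every $n\geq4$ there are closed hyperbolic $n$-manifolds, of arbitrarily large injectivity radius, having an infinite cyclic cover whose fundamental group $N$ is finitely generated and satisfies $H^1(N;\mathfrak{so}(n,1))=0$.
\end{introtheorem}

The groups containing a conjugate of such an $N$ form an open and closed subset of $\cD^n$. In particular, for $n\geq4$ the geometrically finite manifolds are not dense in $\cH^n_\infty$, and neither is any leaf.

To prove Theorem \ref{B}, we take a homomorphism $\phi$ from an arithmetic lattice to $\Z$ with finitely generated kernel, given by Kielak's theorem \cite{Kie}. We then perturb $\phi$ by classes dual to totally geodesic hypersurfaces. The obstruction to rigidity is the variety of characters $\chi$ for which the first cohomology with coefficients in $\mathfrak{so}(n,1)\otimes\chi$ is nonzero. A theorem of Kerckhoff and Storm \cite{KS} forces the codimension one part of this variety to have a very special form, and an $\ell^2$ argument shows that this part disappears in a finite cover. A suitable perturbation of $\phi$ then avoids what is left.

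In dimension three, the path components found in \cite{Z1} are compact leaves, and so are nowhere dense. We show that being a path component is in fact the typical behavior of a leaf.

\begin{introtheorem}\label{C}
For all $(M,f)$ in a dense $G_\delta$ subset of $\cH^3_\infty$, the leaf $\ell(M)$ is both dense in $\cH^3_\infty$ and a path component of it. Consequently every path component of $\cH^3_\infty$ is meager, and $2^{\aleph_0}$ of them are dense.
\end{introtheorem}

Along a path in $\cD^n$, group elements may diverge to infinity or arrive from there. The isomorphism type can even be different at every time \cite{Z2}. The next theorem confines all such behavior to one path component.

\begin{introtheorem}\label{D}
Any two manifolds in the same path component of $\cH^n_\infty$, other than the path component of $\BH^n$, have isomorphic fundamental groups.
\end{introtheorem}

Finally, we remove the symmetry hypothesis from the main result of \cite{Z1}, and give an analogue in higher dimensions. A \textit{block} is a compact oriented $3$-manifold with nonempty boundary that admits a hyperbolic metric with totally geodesic boundary. A path in $M$ is \textit{escaping} if the injectivity radius tends to infinity along it.

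\begin{introtheorem}\label{E}
Let $M$ be a hyperbolic $n$-manifold which is cut into infinitely many compact pieces by a locally finite family of disjoint closed two-sided hypersurfaces.
\begin{enumerate}
\item If $n=3$ and the pieces are blocks of finitely many homeomorphism types, then $\ell(M)$ is a path component of $\cH^3_\infty$.
\item If $n\geq4$ and the hypersurfaces are totally geodesic, then $\ell(M)$ is a path component of $\cH^n_\infty$ if and only if $M$ has no escaping path.
\end{enumerate}
\end{introtheorem}

In (1), both the pattern of the gluing and the gluing maps are arbitrary. These results stop short of a full classification: we do not know whether every path component of $\cH^3_\infty$ other than that of $\BH^3$ is a leaf.

The closest precedent for Theorem \ref{B} is due to Battista \cite{Bat}, who verified by computer the infinitesimal rigidity of an infinite cyclic cover of a cusped manifold in each of the dimensions $4$ and $5$. Our construction is uniform in $n$, and we use compactness of the base to get a closed subset of $\cD^n$. The congruence argument in Section \ref{walls} comes from Millson \cite{Mil} and Bergeron, Haglund and Wise \cite{BHW}, and the tower of covers there is a variant of Agol's \cite{Ago}. The use of poly-$\Z$, virtually abelian quotients of such towers appears in work of Jaikin-Zapirain \cite{JZ}. The tracking of elements along paths is from \cite{Z1,Z2}. The skinning argument in Proposition \ref{glued} adapts the one for symmetric gluings that \cite{Z1} attributes to Cremaschi and Yarmola; see also \cite{CDS}. In dimension two, Warakkagun \cite{War} proved that $\cH^2$ is path connected.

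Section \ref{background} collects background. Section \ref{connectivity} proves Theorem \ref{B} and Theorem \ref{A}(1). Section \ref{paths} treats paths: Theorem \ref{D} is proved in Section \ref{machinery}, Theorems \ref{E} and \ref{A}(2) in Section \ref{gluedsec}, and Theorem \ref{C} in Section \ref{generic}.

\section{Background}\label{background}

\subsection{Hyperbolic manifolds}

Fix $O\in\BH^n$. A group $\Gamma\in\cD^n$ is \textbf{elementary} if it fixes a point at infinity, or equivalently if it is virtually abelian. All nontrivial elements of an elementary group have the same fixed points at infinity, and an elementary group containing a loxodromic element is cyclic. Put
\[\inj_\Gamma(x)=\tfrac12\inf\{d(x,\gamma x)\;|\;1\neq\gamma\in\Gamma\}\in(0,\infty].\]
A path $c:[0,\infty)\to\BH^n$ is \textbf{escaping} for $\Gamma$ if $\inj_\Gamma(c(s))\to\infty$. A geodesic ray ending in the domain of discontinuity is escaping. So a group with no escaping path has the whole sphere as its limit set, and is nonelementary.

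\subsection{The geometric topology}

We identify $\cH^n$ with $\cD^n$, and write $\cD^n_\infty$ for the subspace corresponding to $\cH^n_\infty$; see \cite[Chapter E]{BP}. Convergence $\Gamma_k\to\Gamma$ means that $\Gamma$ contains all accumulation points of sequences $\gamma_k\in\Gamma_k$, and that each element of $\Gamma$ is the limit of such a sequence.

\begin{lemma}\label{local}
Suppose $\Gamma_k\to\Gamma$ in $\cD^n$.
\begin{enumerate}
\item If $\gamma_k,\gamma_k'\in\Gamma_k$ have the same limit in $G$, then $\gamma_k=\gamma_k'$ for large $k$.
\item If $H\leq\Gamma$ is finitely generated, then for large $k$ there are homomorphisms $\rho_k:H\to\Gamma_k$ converging to the inclusion.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) failed, suitable powers of $\gamma_k^{-1}\gamma_k'$ would accumulate on nontrivial elements of $\Gamma$ arbitrarily near $1$. For (2), approximate generators of $H$ by elements of $\Gamma_k$. By (1), each relation of $H$ holds among the approximations for large $k$. By the Hilbert basis theorem, finitely many relations suffice to define $\Hom(H,G)$.
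\end{proof}

It follows that $\inj$ is continuous on $\cD^n\times\BH^n$. Moreover $\Gamma_k\to\{1\}$ exactly when $\inj_{\Gamma_k}(O)\to\infty$. Moving the frame along an escaping path therefore joins $\Gamma$ to the trivial group, as in \cite[\S4.1]{Z1}. The space $\cD^n$ is locally closed in the compact metrizable space of closed subgroups of $G$, and covolume is lower semicontinuous, so $\cD^n_\infty$ is a Polish space.

\subsection{Representations}

Write $c_g$ for conjugation by $g\in G$. Let $H\in\cD^n$ be finitely generated.

\begin{fact}\label{proper}
If $\rho_k\to\rho$ in $\Hom(H,G)$, the group $\rho(H)\in\cD^n$ is nonelementary, and the sequence $c_{g_k}\circ\rho_k$ is bounded, then $g_k$ is bounded.
\end{fact}

Indeed, $\rho(H)$ would fix any accumulation point of $g_k^{-1}O$ at infinity. If the limit set of a nonelementary $H$ lies in no proper round subsphere, then $H$ has trivial centralizer, and so $g\mapsto c_g|_H$ is a closed embedding $G\to\Hom(H,G)$.

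Let $\fg$ be the complexified Lie algebra of $G$ with the adjoint action. Call $H$ \textbf{infinitesimally rigid} if $H^1(H;\fg)=0$. In that case the conjugates of the inclusion form an open subset of $\Hom(H,G)$, by Weil \cite{Wei}.

\begin{theorem}[Kerckhoff--Storm \cite{KS}]\label{KS}
If $n\geq4$, the fundamental group of a compact hyperbolic $n$-manifold with totally geodesic boundary is infinitesimally rigid.
\end{theorem}

Now let $n=3$. Write $D(H)$ for the space of discrete faithful representations $H\to G$, and $\AH(H)$ for its quotient by conjugation. For nonelementary $H$, the set $D(H)$ is closed in $\Hom(H,G)$; we refer to \cite{MT} for this and the rest of the classical deformation theory. By Thurston's hyperbolization theorem, the blocks are the compact oriented irreducible atoroidal acylindrical manifolds whose boundary is nonempty, incompressible, and has components of genus at least two. Thurston \cite{Thu} proved that $\AH(\pi_1B)$ is compact for every block $B$. Fact \ref{proper} gives the following.

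\begin{fact}\label{bounded}
If $\AH(H)$ is compact, any sequence in $D(H)$ that converges on a finitely generated nonelementary subgroup of $H$ has a convergent subsequence.
\end{fact}

\section{Connectivity}\label{connectivity}

\subsection{Walls}\label{walls}

In this subsection $n\geq3$. Let $q=-\sqrt2x_0^2+x_1^2+\dots+x_n^2$, with bilinear form $\langle\cdot,\cdot\rangle$, and realize $\BH^n$ as a sheet of $\{q=-1\}$. The Galois conjugate of $q$ is positive definite, so $q$ is anisotropic over $\Q(\sqrt2)$ and $\Lambda=G\cap\mathrm{GL}_{n+1}(\Z[\sqrt2])$ is a cocompact lattice. The hyperplanes $W_v=v^\perp\cap\BH^n$, for $v\in\Z[\sqrt2]^{n+1}$ with $q(v)>0$, are dense among all hyperplanes, and each has a locally finite $\Lambda$-orbit.

\begin{lemma}\label{wallsystem}
There are a locally finite $\Lambda$-invariant family of hyperplanes, called \textbf{walls}, and a torsion free finite index subgroup $\Lambda^*\leq\Lambda$ with the following properties.
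\begin{enumerate}
\item Every geodesic crosses some wall transversally.
\item Distinct walls in one $\Lambda^*$-orbit are at positive distance, and an element of $\Lambda^*$ preserving a wall preserves each of its sides.
\item Distinct walls $W,W'$ in one $\Lambda^*$-orbit are separated by a wall $W''$ whose $\Lambda^*$-orbit is disjoint from $W$ and $W'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a geodesic segment of length $2$, some $W_v$ separates the hyperplanes orthogonal to the segment at its endpoints, and has positive distance from both. This persists when the segment is perturbed. By cocompactness, the vectors $v$ in a finite union $\mathcal V$ of $\Lambda$-orbits suffice for all segments. Take these $W_v$ as the walls. Then (1) holds.

The form $q$ takes finitely many values on $\mathcal V$. So there is a constant $C$ such that, for $u,v\in\mathcal V$, the Galois conjugate of $\langle u,v\rangle$ has absolute value at most $C$, and $|\langle u,v\rangle|\leq C$ whenever $d(W_u,W_v)\leq2$. Let $\Lambda^*$ be the principal congruence subgroup of an integer level $m>\max(2C,2)$; it is torsion free. A nonzero element of $m\Z[\sqrt2]$ has a conjugate of absolute value at least $m$. Hence, for $\gamma\in\Lambda^*$,
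\begin{equation}\label{cong}
d(W_u,W_v)\leq2\ \text{ and }\ d(\gamma W_u,W_v)\leq2\quad\Longrightarrow\quad\langle\gamma u,v\rangle=\langle u,v\rangle.
\end{equation}
Take $u=v$. If $d(\gamma W_v,W_v)\leq2$, then $q(\gamma v-v)=0$, so $\gamma v=v$. This proves (2), and shows that $d(W,W')>2$ in (3). Thus $W=W_v$ is separated from $W'$ by a wall $W''=W_u$ with $0<d(W_u,W_v)\leq2$. Positive distance means $\langle u,v\rangle^2>q(u)q(v)$, so by (\ref{cong}) no $\Lambda^*$-translate of $W_u$ meets $W$. The same then holds for $W'$.
\end{proof}

Let $\Lambda_0\leq\Lambda^*$ be any finite index subgroup. We define the \textbf{wall tower} $\Lambda_0\geq\Lambda_1\geq\cdots$ inductively. The walls project to a finite set $\cS_i$ of closed connected embedded two-sided totally geodesic hypersurfaces in $M_i=\BH^n/\Lambda_i$. Co-orient each $S\in\cS_i$, and let $\sigma_S:\Lambda_i\to\Z$ be the intersection number with $S$. Put
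\[K_i=\bigcap_{S\in\cS_i}\ker\sigma_S,\qquad\Lambda_{i+1}=\{\gamma\in\Lambda_i\;|\;\sigma_S(\gamma)\text{ is even for all }S\in\cS_i\}.\]
These groups are normal in $\Lambda_0$, since $\Lambda_0$ permutes the $\sigma_S$ up to sign. The restriction of $\sigma_S$ to $\Lambda_{i+1}$ is a signed sum of the classes $\sigma_{S'}$ with $S'\in\cS_{i+1}$ lying over $S$. Therefore $K_{i+1}\leq K_i\leq\Lambda_{i+1}$.

\begin{lemma}\label{tower}
Any two distinct walls lie in different $\Lambda_i$-orbits for large $i$, and $\bigcap\Lambda_i=\{1\}$.
\end{lemma}

\begin{proof}
We may assume the walls $W,W'$ lie in one $\Lambda_0$-orbit, and we induct on the number of walls separating them. Choose $W''$ as in Lemma \ref{wallsystem}(3). The walls of $\Lambda_0W''$ that separate $W$ from $W'$ are finite in number and pairwise disjoint, and any two of them are separated by fewer walls than $W$ and $W'$ are. By induction they lie in different $\Lambda_i$-orbits for some $i$.

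Suppose $\gamma\in\Lambda_i$ and $\gamma W=W'$, and take $x\in W$. The orbit $\Lambda_iW''$ is disjoint from $W$ and $W'$, so $W''$ is its only member separating $x$ from $\gamma x$. Thus $\sigma_S(\gamma)=\pm1$, where $S\in\cS_i$ is the image of $W''$, and $\gamma\notin\Lambda_{i+1}$. This proves the first claim.

An element of $\bigcap\Lambda_i$ therefore preserves every wall. But a nontrivial element of $\Lambda_0$ moves any wall that crosses its axis transversally.
\end{proof}

\subsection{Rigid cyclic covers}

From now on in this section, $n\geq4$. A group is RFRS if it has a descending chain of finite index normal subgroups, with trivial intersection, in which each term contains the kernel of the map from the preceding term to its rational homology. Kielak \cite{Kie} proved that an infinite finitely generated RFRS group with vanishing first $\ell^2$-Betti number has a finite index subgroup mapping onto $\Z$ with finitely generated kernel.

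By Lemma \ref{tower}, finite index subgroups of $\Lambda^*$ are RFRS. Their first $\ell^2$-Betti numbers vanish \cite[Theorem 1.62]{Luc}. Using residual finiteness, we may thus choose $\Lambda_0\leq\Lambda^*$, with $M_0$ of injectivity radius as large as we like, together with an epimorphism $\phi:\Lambda_0\to\Z$ whose kernel is finitely generated. Let $\Lambda_i$ be the wall tower of this group.

Let $T_i=(\C^*)^{\cS_i}$. For $(z,y)\in\C^*\times T_i$, define a character of $\Lambda_i$ by
\[\chi_{z,y}(\gamma)=z^{\phi(\gamma)}\prod_{S\in\cS_i}y_S^{\sigma_S(\gamma)},\]
and set
\[V_i=\{(z,y)\;|\;H^1(\Lambda_i;\fg\otimes\chi_{z,y})\neq0\},\qquad Z_i=\{z\;|\;\{z\}\times T_i\subseteq V_i\}.\]
This cohomology is computed by matrices of Laurent polynomials in $(z,y)$, so $V_i$ is Zariski closed. A \textbf{torsion point} of an algebraic torus is one whose coordinates are roots of unity.

\begin{lemma}\label{divisors}
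$V_i$ contains no torsion point, $Z_i$ is finite, and the irreducible components of $V_i$ of codimension one are the sets $\{z\}\times T_i$ with $z\in Z_i$.
\end{lemma}

\begin{proof}
Fix $S\in\cS_i$, and suppose that all coordinates of $(z,y)$, except possibly $y_S$, are roots of unity. We claim that $(z,y)\notin V_i$. Put $E=\fg\otimes\chi_{z,y}$, and let $X$ range over the one or two components of $M_i$ cut along $S$. The Mayer--Vietoris sequence contains
\[H^0(\pi_1S;E)\longrightarrow H^1(\Lambda_i;E)\longrightarrow\bigoplus_XH^1(\pi_1X;E).\]
Since $\sigma_S$ vanishes on $\pi_1X$, the character has finite order there. Hence $H^1(\pi_1X;E)$ injects into $H^1(\pi_1X';\fg)$ for a finite cover $X'$ of $X$, and this group vanishes by Theorem \ref{KS}. Likewise, a vector in $H^0(\pi_1S;E)$ is fixed under the adjoint action by a finite index subgroup of $\pi_1S$. By Borel density it is fixed by $\mathrm{SO}_0(n-1,1)$, so it is zero. The claim follows.

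In particular $V_i$ is a proper subvariety without torsion points, and $Z_i$ is finite. A component of codimension one is the zero set of an irreducible Laurent polynomial $p$. Write $p=\sum_kp_ky_S^k$, where the $p_k$ involve only the other variables. When those variables are roots of unity, the claim says that $p$ has no zero $y_S\in\C^*$, so exactly one $p_k$ is nonzero there. Torsion points are Zariski dense, so $p_kp_l=0$ identically for $k\neq l$. Thus only one power of $y_S$ occurs in $p$. This holds for every $S$, so $p$ is a monomial times a polynomial in $z$ alone.
\end{proof}

The proof just given is the only place where this section uses $n\geq4$.

\begin{prop}\label{empty}
$Z_i=\varnothing$ for large $i$.
\end{prop}

\begin{proof}
Since $Z_0$ is finite, it suffices to show that the sets $Z_i$ decrease and have empty intersection. Fix $z\in\C^*$, and let $L$ be the $\Lambda_0$-module $\fg\otimes z^\phi$.

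\smallskip
\textit{Step 1: if $z\notin Z_i$, then $z\notin Z_{i+1}$.} The points $y$ with $(z,y)\notin V_i$ form a nonempty Zariski open set. So we can choose $y$ with $(z,uy)\notin V_i$ for all $u\in\{\pm1\}^{\cS_i}$. Every character of the abelian group $\Lambda_i/\Lambda_{i+1}$ has the form $\chi_{1,u}$, so Shapiro's lemma gives $H^1(\Lambda_{i+1};\fg\otimes\chi_{z,y})=0$. The restriction of $\chi_{z,y}$ to $\Lambda_{i+1}$ is $\chi_{z,y'}$ for some $y'\in T_{i+1}$, as required.

\smallskip
\textit{Step 2: if $z\in Z_i$, then $\dim H^1(\Lambda_i;L)\geq[\Lambda_0:\Lambda_i]$.} Let $A=\Lambda_i/K_i$ and $Q=\Lambda_0/K_i$. The group $A$ embeds in $\Z^{\cS_i}$, so each of its characters has the form $\chi_{1,y}$. Let $F$ be the fraction field of $\C A$, and put
\[d=\dim_FH^1(\Lambda_i;L\otimes_\C F).\]
The rank over $F$ of a matrix over $\C A$ is its generic, and maximal, rank under specialization. Thus $d$ is the minimum of $\dim H^1(\Lambda_i;L\otimes\chi_{1,y})$ over $y\in T_i$. Hence $1\leq d\leq\dim H^1(\Lambda_i;L)$, and it is enough to show that $[\Lambda_0:\Lambda_i]$ divides $d$.

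The series $\Lambda_0\geq K_0\geq\dots\geq K_i$ has finitely generated free abelian quotients, because $K_j/K_{j+1}\leq\Lambda_{j+1}/K_{j+1}$. So $Q$ is poly-$\Z$, and $\C Q$ has no zero divisors. As $A$ is normal in $Q$, we may invert the nonzero elements of $\C A$ to obtain a ring $\mathbb D=\C Q\otimes_{\C A}F$. It has no zero divisors, and has dimension $[\Lambda_0:\Lambda_i]$ over $F$ on either side. It is therefore a division ring. As a left $\Lambda_0$-module, $\mathbb D$ is induced from the $\Lambda_i$-module $F$. Shapiro's lemma gives an isomorphism of right $F$-vector spaces
\[H^1(\Lambda_i;L\otimes_\C F)\cong H^1(\Lambda_0;L\otimes_\C\mathbb D).\]
The right side is a right $\mathbb D$-vector space, which proves the divisibility.

\smallskip
\textit{Step 3: $\dim H^1(\Lambda_i;L)/[\Lambda_0:\Lambda_i]\to0$.} We combine Kazhdan's inequality with L\"uck's argument for mapping tori; see \cite[Chapters 1 and 13]{Luc}. For $\Lambda'\leq\Lambda_0$ of finite index, let $\beta(\Lambda')$ be the von Neumann dimension of the reduced first cohomology of $\Lambda'$ with coefficients in $L\otimes\ell^2\Lambda'$. Then $\beta(\Lambda')=[\Lambda_0:\Lambda']\,\beta(\Lambda_0)$, and $\beta(\Lambda')\leq r\dim L$ if $\Lambda'$ has $r$ generators. The subgroups $\phi^{-1}(k\Z)$ have index $k$ and boundedly many generators, since $\ker\phi$ is finitely generated. So $\beta(\Lambda_0)=0$.

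Fix a finite cell structure on $M_0$ and a basis of $L$. The $L$-twisted coboundary maps are then matrices over $\C\Lambda_0$, and so is the Laplacian $\Delta$ in degree one. Let $\mu_i$ be the spectral measure of $\Delta$ on $\ell^2(\Lambda_0/\Lambda_i)$, divided by the index, and let $\mu$ be its spectral measure on $\ell^2\Lambda_0$. These measures are supported in a common interval. Their moments converge, since the $\Lambda_i$ are normal with trivial intersection. So $\mu_i\to\mu$ weakly, and
\[\limsup_i\frac{\dim H^1(\Lambda_i;L)}{[\Lambda_0:\Lambda_i]}=\limsup_i\mu_i(\{0\})\leq\mu(\{0\})=\beta(\Lambda_0)=0.\]

Steps 2 and 3 show that $z$ cannot lie in every $Z_i$.
\end{proof}

\begin{lemma}\label{slice}
Let $V\subseteq(\C^*)^b$ be a Zariski closed set of codimension at least two that contains no torsion point. Then every nonempty open cone $U\subseteq\R^b$ contains a nonzero integer vector $a$ such that $(x^{a_1},\dots,x^{a_b})\notin V$ for all $x\in\C^*$.
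\end{lemma}

\begin{proof}
If $b=1$, then $V$ is empty. Let $b\geq2$. Subtori of codimension one correspond to rational hyperplanes in $\R^b$, and infinitely many of these meet $U$. A component of $V$ of codimension two lies in at most one such subtorus. Otherwise it would be a component of the intersection of two of them, and every such component contains torsion points. So there is a subtorus $T'$ whose hyperplane meets $U$ and which contains no codimension two component of $V$. Then $V\cap T'$ has codimension at least two in $T'$, and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Choose $i$ with $Z_i=\varnothing$. By Lemma \ref{divisors}, $V_i$ satisfies the hypotheses of Lemma \ref{slice}. The restriction of $\phi$ to $\Lambda_i$ is nonzero and has finitely generated kernel. By Bieri, Neumann and Strebel \cite{BNS}, this property holds for all integral classes in an open cone about $\phi$ in $H^1(\Lambda_i;\R)$. So Lemma \ref{slice} provides an integer vector $a$ such that
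\[\psi=a_0\phi+\sum_{S\in\cS_i}a_S\sigma_S:\Lambda_i\to\Z\]
is nonzero, $N=\ker\psi$ is finitely generated, and $H^1(\Lambda_i;\fg\otimes x^\psi)=0$ for all $x\in\C^*$.

Suppose $H^1(N;\fg)\neq0$. This space is finite dimensional, so the action of $\Lambda_i/N\cong\Z$ on it has an eigenvector. Hence $H^1(N;\fg\otimes x^\psi)$ has a nonzero invariant vector for some $x\in\C^*$. Since $\Z$ has cohomological dimension one, the inflation--restriction sequence shows that every invariant vector comes from $H^1(\Lambda_i;\fg\otimes x^\psi)=0$. This is a contradiction.
\end{proof}

\subsection{Connected components}

\begin{prop}\label{clopen}
Let $N$ be a finitely generated, infinitesimally rigid normal subgroup of a torsion free cocompact lattice $\Lambda'\leq G$, with $\Lambda'/N\cong\Z$. Then
\[\mathcal U_N=\{\Gamma\in\cD^n_\infty\;|\;\Gamma\text{ contains a conjugate of }N\}\]
is open and closed in $\cD^n_\infty$, and the injectivity radius is uniformly bounded above on it.
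\end{prop}

\begin{proof}
Suppose $\Gamma_k\to\Gamma$ and $gNg^{-1}\leq\Gamma$. By Lemma \ref{local}(2) there are homomorphisms $gNg^{-1}\to\Gamma_k$ converging to the inclusion. By Weil's theorem these are eventually conjugations. So $\mathcal U_N$ is open.

Write $G=C\Lambda'$ with $C$ compact. Every conjugate of $N$ is $gNg^{-1}$ for some $g\in C$. If $g_kNg_k^{-1}\leq\Gamma_k\to\Gamma$ with $g_k\in C$, then $gNg^{-1}\leq\Gamma$ for any accumulation point $g$ of $g_k$. So $\mathcal U_N$ is closed.

Finally, $\inj_N$ is finite, continuous and $\Lambda'$-invariant, hence bounded. Passing to a larger group does not increase the injectivity radius.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(1)]
For $n=3$, see \cite[\S3.1]{Z1}. For $n\geq4$, use Theorem \ref{B} to choose groups $N_1,N_2,\dots$ such that the injectivity radius of $N_j$ everywhere exceeds the bounds for $\mathcal U_{N_1},\dots,\mathcal U_{N_{j-1}}$. For $i<j$, the open and closed set $\mathcal U_{N_i}$ contains $N_i$ but not $N_j$. So these groups lie in distinct components.
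\end{proof}

Every group in $\mathcal U_N$ has infinite covolume and full limit set, so none is geometrically finite. Thus geometrically finite groups are not dense in $\cD^n_\infty$. No leaf is dense either, since leaves are connected.

\section{Paths}\label{paths}

\subsection{Path machinery}\label{machinery}

Let $t\mapsto\Gamma_t$, $t\in[0,1]$, be a path in $\cD^n$. We recall the tracking maps of \cite{Z1,Z2}. The set $\mathcal E=\{(t,\gamma)\;|\;\gamma\in\Gamma_t\}$ is closed in $[0,1]\times G$. By Lemma \ref{local}(1), its projection to $[0,1]$ is a local homeomorphism. Each component of $\mathcal E$ is therefore the graph of a continuous map from a relatively open interval to $G$, and this map diverges at any endpoint missing from the interval.

We say that $\gamma\in\Gamma_s$ \textbf{survives} to time $t$ if the component through $(s,\gamma)$ has a point over $t$. We then write that point as $(t,J_{s,t}(\gamma))$. Products and inverses of continuous sections of $\mathcal E$ are continuous sections. So the elements surviving to time $t$ form a subgroup, on which $J_{s,t}$ is an injective homomorphism with inverse $J_{t,s}$. In particular, a finitely generated subgroup of $\Gamma_s$ survives to all times near $s$.

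The next lemma is a form of the ``chromatography'' of \cite{Z2}.

\begin{lemma}\label{subpath}
For $A\leq\Gamma_s$, let $A_t\leq\Gamma_t$ be the image under $J_{s,t}$ of the elements of $A$ that survive to time $t$. Then $t\mapsto A_t$ is a path in $\cD^n$.
\end{lemma}

\begin{proof}
The set $\{(t,\gamma)\;|\;\gamma\in A_t\}$ is a union of components of the locally connected space $\mathcal E$. It is thus both closed and open in $\mathcal E$, which gives the two conditions for convergence.
\end{proof}

Our main tool says that new elements can only appear in the presence of an escaping path.

\begin{prop}\label{birth}
Suppose $A\leq\Gamma_1$ survives to time $0$, and none of the groups $A_t=J_{1,t}(A)$ has an escaping path. Then all of $\Gamma_1$ survives to time $0$.
\end{prop}

\begin{proof}
Write $\gamma_t=J_{1,t}(\gamma)$. Suppose $\psi\in\Gamma_1$ does not survive. After discarding an initial part of the path, we may assume that $\psi_t$ is defined for $t>0$ and diverges as $t\to0$. For $t>0$, the map $J_{1,t}$ is an injective homomorphism on $\langle A,\psi\rangle$.

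Choose $t_k\to0$ so that $\psi_{t_k}^{\pm1}O$ converge to points $\xi^\pm$ at infinity. Replacing $\psi$ by $\alpha\psi$, with $\alpha\in A$, replaces $\xi^+$ by $\alpha_0\xi^+$ and leaves $\xi^-$ unchanged. As $A_0$ is nonelementary, we may assume $\xi^+\neq\xi^-$. The segments $[\psi_{t_k}^{-1}O,\psi_{t_k}O]$ then pass boundedly close to $O$, while $d(O,\psi_{t_k}O)\to\infty$. So, after discarding finitely many $k$, the elements $\psi_{t_k}$ are loxodromic, their axes pass boundedly close to $O$, and their translation lengths tend to infinity.

Put $\tau=t_1$. The forward ray along the axis of $\psi_\tau$ is not escaping for $A_\tau$. Hence there are integers $m_j\to\infty$ and nontrivial $\varphi^{(j)}\in A$ such that $\varphi^{(j)}_\tau$ moves $\psi_\tau^{m_j}O$ a bounded distance. By discreteness of $\Gamma_\tau$, the elements $\psi^{-m_j}\varphi^{(j)}\psi^{m_j}$ take only finitely many values. Equating two of them, we find
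\[1\neq\varphi\in A\quad\text{and}\quad m\geq2\quad\text{with}\quad\psi^m\varphi\psi^{-m}\in A.\]

Since $A$ survives to time $0$, the element $\varphi_{t_k}$ moves both $O$ and $\psi_{t_k}^{-m}O$ a distance bounded independently of $k$. The points $\psi_{t_k}^{-1}O$ and $\psi_{t_k}^{-2}O$ lie boundedly close to the segment joining these two points. By convexity of displacement, they too are moved a bounded distance.

Let $\varphi'=\psi\varphi\psi^{-1}$. Then $\varphi'_{t_k}$ moves $O$ a bounded distance, so $\varphi'$ survives to time $0$. Both $\varphi_{t_k}$ and $\varphi'_{t_k}$ move $\psi_{t_k}^{-1}O$ a bounded distance, so $\varphi_0$ and $\varphi_0'$ fix $\xi^-$. Therefore $\langle\varphi,\varphi'\rangle$ is virtually abelian. It follows that $\varphi_\tau$ and $\varphi_\tau'$ have the same fixed points at infinity; that is, $\psi_\tau$ preserves the fixed point set of $\varphi_\tau$. So $\langle\varphi_\tau,\psi_\tau\rangle$ is elementary, hence cyclic, and $\varphi^p=\psi^r$ for some $p,r\neq0$. This is impossible: $\varphi_{t_k}^p$ converges, while the translation length of $\psi_{t_k}^r$ tends to infinity.
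\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $\Gamma_t$ be a path in $\cD^n_\infty$ outside the path component of $\{1\}$, and let $A\leq\Gamma_1$ consist of the elements that survive to time $0$. Lemma \ref{subpath}, applied to the whole group $\Gamma_0$, joins $\Gamma_0$ to $A$. Applied to $A$, it joins $A$ to each $J_{1,t}(A)$. These paths consist of subgroups of the $\Gamma_t$, so they lie in $\cD^n_\infty$. Hence no $J_{1,t}(A)$ has an escaping path, and $A=\Gamma_1$ by Proposition \ref{birth}. By symmetry all of $\Gamma_0$ survives to time $1$, so $J_{0,1}$ is an isomorphism.
\end{proof}

Call $\Gamma\in\cD^n$ \textbf{path rigid} if, for every path with $\Gamma_0=\Gamma$ and all sufficiently small $t$, the whole of $\Gamma$ survives to time $t$ and $J_{0,t}=c_{g_t}|_\Gamma$ for some $g_t\in G$.

\begin{prop}\label{criterion}
If $\Gamma$ is path rigid and has no escaping path, then its leaf is a path component of $\cD^n$.
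\end{prop}

\begin{proof}
Let $\Gamma_0=\Gamma$. Call $t$ \textit{good} if $J_{0,t}$ is a conjugation $c_{g_t}$ carrying $\Gamma$ onto $\Gamma_t$. Path rigidity and Proposition \ref{birth}, with $A=J_{0,t}(\Gamma)$, show that all small $t$ are good. The same argument applies starting from any good time. So it remains to show that $b$ is good whenever all $t<b$ are.

The limit set of $\Gamma$ is the whole sphere, so some finitely generated subgroup has limit set in no proper subsphere. Hence $g_t$ is unique and continuous for $t<b$.

Suppose $\Gamma_b$ is elementary. It then has an escaping path $c$. By continuity of $\inj$, if $s(t)\to\infty$ slowly enough as $t\to b$, then $\inj_{\Gamma_t}(c(s(t)))\to\infty$. So $t\mapsto g_t^{-1}c(s(t))$ is an escaping path for $\Gamma$, a contradiction.

Thus $\Gamma_b$ has a finitely generated nonelementary subgroup. This subgroup survives to some good time $t<b$, so it equals $J_{0,b}(H)$ for a nonelementary $H\leq\Gamma$. Since $c_{g_t}|_H$ converges as $t\to b$, Fact \ref{proper} gives $t_k\to b$ with $g_{t_k}\to g\in G$. Then $\Gamma_b=g\Gamma g^{-1}$ and $J_{0,b}=c_g|_\Gamma$.
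\end{proof}

We will also use the following observation from \cite[\S4.3]{Z1}.

\begin{lemma}\label{survive}
Let $n=3$, and let $H'\leq H\leq\Gamma_0$ be finitely generated and nonelementary, with $\AH(H)$ compact. If $H'$ survives to time $\varepsilon$, then so does $H$.
\end{lemma}

\begin{proof}
Otherwise there is a first time $b\leq\varepsilon$ at which a generator of $H$ diverges. Applying Fact \ref{bounded} to $J_{0,t_k}|_H$, with $t_k$ increasing to $b$, gives a contradiction.
\end{proof}

\subsection{Glued manifolds}\label{gluedsec}

Let $M=\BH^n/\Gamma$ be as in Theorem \ref{E}. Exhaust $M$ by connected finite unions of pieces $X_1\subseteq X_2\subseteq\cdots$, with $X_k\subseteq\operatorname{int}X_{k+1}$. Let $H_1\leq H_2\leq\cdots$ be their fundamental groups, so that $\Gamma=\bigcup H_k$. In case (1) we call $M$ and $\Gamma$ \textbf{block-glued}. Each $X_k$ is then itself a block.

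\begin{prop}\label{glued}
Let $\Gamma$ be block-glued.
\begin{enumerate}
\item Each $H_k$ is convex cocompact. Any homomorphism $\rho:\Gamma\to G$ that is discrete and faithful on every $H_k$ is conjugate to the inclusion in $\Isom(\BH^3)$.
\item $\Gamma$ has no escaping path.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the Bass--Serre tree of the decomposition of $M$. In the fundamental group of a block, distinct conjugates of boundary subgroups intersect trivially. So a nontrivial element of $\Gamma$ fixes at most one edge of the tree. It follows that for any connected finite union of pieces $X$, and all large $k$,
\begin{equation}\label{peripheral}
\text{no nontrivial element of $\pi_1X$ is conjugate into a boundary subgroup of $H_k$.}
\end{equation}

(1) By the theorems of Johannson \cite{Joh} and Bonahon \cite{Bon}, $\rho|_{H_k}$ is induced by a homeomorphism from $\operatorname{int}X_k$ to $\BH^3/\rho(H_k)$. A loop with parabolic holonomy can be homotoped out of every compact set, so by (\ref{peripheral}) the group $\rho(\pi_1X)$ has no parabolics. By Canary's covering theorem \cite{Can}, a geometrically infinite end of $\BH^3/\rho(\pi_1X)$ would finitely cover an end of $\BH^3/\rho(H_k)$, again contradicting (\ref{peripheral}). So $\rho(\pi_1X)$ is convex cocompact. This applies in particular to the inclusion.

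The homeomorphisms above lift to the covers corresponding to the pieces and the gluing surfaces. A homeomorphism of the interior of a block that is homotopic to the identity preserves orientation. So these homeomorphisms all preserve orientation or all reverse it. After conjugating $\rho$ by a reflection, we may assume they preserve it.

For each piece $B$, the restriction of $\rho$ to $\pi_1B$ is now determined up to conjugacy by its conformal boundary $x_B(\rho)$, a point in the Teichm\"uller space $\mathcal T(\partial B)$. Let $\mathrm{sk}_B:\mathcal T(\partial B)\to\mathcal T(\overline{\partial B})$ be the skinning map. Suppose $B$ and $B'$ meet along $S$. The two conformal boundary components of the quasi-Fuchsian group $\rho(\pi_1S)$ are the $S$-coordinates of $x_B(\rho)$ and of $x_{B'}(\rho)$. Therefore, identifying the two copies of $S$ by the gluing map,
\begin{equation}\label{skin}
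x_{B'}(\rho)|_S=\mathrm{sk}_B(x_B(\rho))|_S.
\end{equation}

Give each $\mathcal T(\partial B)$ the maximum of the Teichm\"uller metrics of its factors. The gluing maps act by isometries. The skinning map of a block has bounded image, by Thurston's theorem (see \cite{Ken}), and is uniformly contracting, by McMullen \cite{McM}. As there are finitely many types of pieces, we may use one diameter bound and one contraction constant $\kappa<1$ for all of them. Let
\[\delta=\sup_Bd\big(x_B(\rho),x_B(\iota)\big),\]
where $\iota$ is the inclusion. By (\ref{skin}), $\delta$ is finite and $\delta\leq\kappa\delta$. So $\delta=0$.

Thus $\rho$ is a conjugation on each vertex group of the tree. The conjugators at adjacent vertices agree, because edge groups have trivial centralizer in $G$. After conjugating, $\rho$ is the identity on all vertex groups. For any $\gamma\in\Gamma$, the element $\gamma^{-1}\rho(\gamma)$ then centralizes a vertex group, so $\rho=\iota$.

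(2) Let $\CH(H_k)$ be the convex hull of the limit set of $H_k$. The boundary of the convex core $\CH(H_k)/H_k$ is intrinsically hyperbolic, and its components are incompressible of uniformly bounded genus. So there is a constant $R$, independent of $k$, such that every point of $\partial\CH(H_k)$ is moved at most $R$ by a nontrivial element conjugate into a boundary subgroup of $H_k$.

Every $x\in\BH^3$ lies in some $\CH(H_k)$. If not, the nearest points to $x$ in these increasing convex sets would form a bounded sequence of boundary points. By discreteness, a single nontrivial element would then be conjugate into a boundary subgroup of $H_k$ for infinitely many $k$, contrary to (\ref{peripheral}).

An escaping path would have a tail along which $\inj_\Gamma>R$. This tail starts in some $\CH(H_k)$ and cannot cross its boundary. But $\inj_\Gamma$ is bounded on $\CH(H_k)$, since $H_k$ acts cocompactly there.
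\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
Take a path with $\Gamma_0=\Gamma$, and choose $\varepsilon>0$ such that $H_1$ survives to time $\varepsilon$.

(1) By Lemma \ref{survive}, all of $\Gamma$ survives to time $\varepsilon$. By Proposition \ref{glued}(1), each $J_{0,t}$ with $t\leq\varepsilon$ is conjugation by an isometry of $\BH^3$. By continuity this isometry preserves orientation. So $\Gamma$ is path rigid, and Propositions \ref{glued}(2) and \ref{criterion} apply.

(2) Each $X_k$ is the convex core of $\BH^n/H_k$, so the limit set of $H_k$ lies in no proper subsphere. By Theorem \ref{KS}, Weil's theorem and Fact \ref{proper}, the conjugates of the inclusion form an open and closed subset of $\Hom(H_k,G)$. Hence $J_{0,t}|_{H_1}=c_{g_t}|_{H_1}$ for a unique continuous path $g_t$, $t\in[0,\varepsilon]$. As long as $H_k$ survives, $J_{0,t}|_{H_k}$ is also a conjugation, necessarily by $g_t$. So no element diverges in $[0,\varepsilon]$, and $\Gamma$ is path rigid. If there is no escaping path, Proposition \ref{criterion} applies. If there is one, the path component of $\Gamma$ contains $\{1\}$ and is not a leaf.
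\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(2)]
We first find a compact hyperbolic $n$-manifold $B$ with totally geodesic boundary having $b\geq3$ boundary components. In a wall tower, take a wall $W$ and a component of the complement of $\Lambda_0W$. This component is bounded by at least three walls, since otherwise it would contain arbitrarily large balls, contradicting cocompactness. By Lemma \ref{tower}, three such walls lie in different $\Lambda_i$-orbits for some $i$. Let $B$ be the corresponding piece of $M_i$ cut along the image of $\Lambda_0W$.

Regard $B$ as an orbifold with mirror boundary. Its orbifold fundamental group $\hat\Lambda\leq\Isom(\BH^n)$ maps onto the free product of $b$ copies of $\Z/2$, whose even subgroup is free of rank $b-1\geq2$. This free group has $2^{\aleph_0}$ subgroups of infinite index. Their preimages lie in $\cD^n_\infty$, and the quotient manifolds are glued from copies of $B$ and its mirror image along totally geodesic hypersurfaces. They have bounded injectivity radius, so their leaves are path components by Theorem \ref{E}.

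All these groups contain $\pi_1B$, which is finitely generated with trivial centralizer. So only countably many $g\in G$ conjugate $\pi_1B$ into $\hat\Lambda$, and each leaf contains only countably many of the groups. This gives $2^{\aleph_0}$ path components. There are no more, since $\cD^n_\infty$ is Polish.
\end{proof}

\subsection{Generic leaves}\label{generic}

In this subsection $n=3$. We use two results of Zevenbergen \cite[\S3.2]{Z1}. The first is that $\cH^3_\infty$ has a dense leaf. The second is the following.

\begin{prop}[Zevenbergen]\label{pants}
Every point of $\cH^3_\infty$ is a limit of framed geometrically finite manifolds $(M_j,f_j)\in\cH^3_\infty$ such that the convex core of $M_j$ is bounded by totally geodesic thrice punctured spheres and contains the ball of radius $j$ about the basepoint.
\end{prop}

\begin{lemma}\label{dense}
Block-glued manifolds are dense in $\cH^3_\infty$.
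\end{lemma}

\begin{proof}
Let $P$ be a convex core as in Proposition \ref{pants}, with its frame. It suffices to approximate, by block-glued manifolds, some framed manifold containing an isometric copy of $\operatorname{int}P$.

Take a block with at least three boundary components, as constructed above, and pare one boundary component along a pants decomposition. By Thurston's theorem, the result has a finite volume hyperbolic structure $P'$ with totally geodesic boundary. This boundary consists of thrice punctured spheres and at least two closed surfaces. Each of $P$ and $P'$ has an even number of thrice punctured spheres in its boundary, since the punctures are paired by the cusps. Glue one sphere of $P$ to one of $P'$, and glue the remaining spheres in pairs, always by orientation reversing isometries. We obtain a complete connected oriented manifold $X$ of finite volume, whose boundary is closed, totally geodesic and disconnected.

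Let $Y$ be the double of $X$. Let $X^{(j)}$ be obtained by Dehn filling all cusps of $X$ along slopes whose lengths tend to infinity. By the hyperbolic Dehn surgery theorem \cite[Chapter E]{BP}, the doubles $Y^{(j)}$ of $X^{(j)}$ are closed hyperbolic manifolds for large $j$, and they converge geometrically to $Y$. A compact manifold with nonempty boundary and hyperbolic double is a block, so $X^{(j)}$ is a block.

A component $S$ of $\partial X$ is nonseparating in $Y$ and in $Y^{(j)}$. The infinite cyclic cover of $Y^{(j)}$ dual to $S$ is block-glued. The almost isometric embeddings of compact subsets of $Y$ into $Y^{(j)}$ respect intersection numbers with $S$, so they lift to the covers. Hence these covers converge to the infinite cyclic cover of $Y$ dual to $S$, which contains $\operatorname{int}P$.
\end{proof}

\begin{lemma}\label{noescape}
The groups with no escaping path contain a dense $G_\delta$ subset of $\cD^3_\infty$.
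\end{lemma}

\begin{proof}
Let $\mathcal B_r$ be the set of $(M,f)\in\cH^3_\infty$ having a compact codimension zero submanifold $K$ whose interior contains the closed ball of radius $r$ about the basepoint, and with $\inj<2$ on $\partial K$. This set is open, since $K$ embeds almost isometrically in nearby manifolds and $\inj$ is continuous.

It is dense by Proposition \ref{pants}. Indeed, take $K$ to be the convex core with small cusp neighborhoods removed. A thrice punctured sphere has area $2\pi$, so it contains no embedded disk of radius $2$.

Suppose $(M,f)\in\bigcap_r\mathcal B_r$ had an escaping path. A tail of it would have $\inj>2$ throughout, and would start in one of the sets $K$. It could never leave $K$, which is absurd since $\inj$ is bounded on $K$.
\end{proof}

\begin{lemma}\label{genrigid}
The path rigid groups contain a dense $G_\delta$ subset of $\cD^3_\infty$.
\end{lemma}

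\begin{proof}
For an integer $r\geq1$, let $\Gamma(r)=\{\gamma\in\Gamma\;|\;d(O,\gamma O)\leq r\}$. Let $\mathcal R_r$ be the set of $\Gamma\in\cD^3_\infty$ having a nonelementary convex cocompact subgroup $H\supseteq\Gamma(r)$ such that:
\begin{enumerate}
\item $\AH(H)$ is compact;
\item for each $\gamma\in\Gamma(r)$, the function $\rho\mapsto\tr^2\rho(\gamma)$ has image of diameter less than $1/r$ on the path component $D_0(H)$ of the inclusion in $D(H)$.
\end{enumerate}

\textit{$\mathcal R_r$ is open.} Let $\Gamma_k\to\Gamma\in\mathcal R_r$, and take $\rho_k:H\to\Gamma_k$ as in Lemma \ref{local}(2). By Marden's stability theorem, for large $k$ the representation $\rho_k$ is faithful and convex cocompact, and lies in $D_0(H)$. Also $\Gamma_k(r)\subseteq\rho_k(\Gamma(r))$ for large $k$. Indeed, any sequence $\gamma_k\in\Gamma_k(r)$ subconverges to some $\gamma\in\Gamma(r)$, and along the subsequence $\gamma_k=\rho_k(\gamma)$ eventually, by Lemma \ref{local}(1). So $\rho_k(H)$ shows that $\Gamma_k\in\mathcal R_r$.

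\textit{$\mathcal R_r$ is dense.} By Lemma \ref{dense}, it suffices to show that it contains every block-glued $\Gamma=\bigcup H_k$. Choose $0<\delta<1/(2r)$ different from all the numbers $|\tr^2\gamma-\overline{\tr^2\gamma}|$ with $\gamma\in\Gamma(r)$. Suppose that (2) fails for $H_k$ for all large $k$. By the intermediate value theorem, there are $\gamma\in\Gamma(r)$ and, for infinitely many $k$, representations $\rho_k\in D_0(H_k)$ with
\[|\tr^2\rho_k(\gamma)-\tr^2\gamma|=\delta.\]
Conjugate and pass to a subsequence so that $\rho_k$ converges on $H_1$. By Fact \ref{bounded} and a diagonal argument, a further subsequence converges to a homomorphism $\rho:\Gamma\to G$ that is discrete and faithful on each $H_j$. By Proposition \ref{glued}(1), $\tr^2\rho(\gamma)$ equals $\tr^2\gamma$ or its complex conjugate. This contradicts the choice of $\delta$.

\textit{Every $\Gamma\in\bigcap_r\mathcal R_r$ is path rigid.} Take a path with $\Gamma_0=\Gamma$. Choose a finitely generated nonelementary $H'\leq\Gamma$, and $\varepsilon>0$ such that $H'$ survives to time $\varepsilon$. For large $r$, the subgroup $H$ in the definition of $\mathcal R_r$ contains $H'$. By Lemma \ref{survive} it survives to time $\varepsilon$, and $J_{0,t}|_H\in D_0(H)$ for $t\leq\varepsilon$. Letting $r\to\infty$, we see that $\Gamma$ survives to time $\varepsilon$, and that $\tr^2J_{0,t}(\gamma)=\tr^2\gamma$ for all $\gamma\in\Gamma$. Irreducible representations of a finitely generated group in $\mathrm{PSL}_2\C$ with the same squared traces are conjugate \cite{HP}. On subgroups containing $H'$ the conjugator is unique, so $J_{0,t}$ is a conjugation on all of $\Gamma$.
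\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The union of the leaves meeting a given nonempty open set is open. It is also dense, because it contains a dense leaf. Intersecting over a countable basis, we find that the points with dense leaf form a dense $G_\delta$ set. Let $\mathcal G$ be its intersection with the dense $G_\delta$ sets of Lemmas \ref{noescape} and \ref{genrigid}. By Proposition \ref{criterion}, the leaf through each point of $\mathcal G$ is a dense path component.

Every leaf is $\sigma$-compact. It has empty interior, since finitely generated groups and infinitely generated groups are both dense, by Proposition \ref{pants} and Lemma \ref{dense}. So leaves are meager. A path component either meets $\mathcal G$, in which case it is a leaf, or is disjoint from $\mathcal G$. In both cases it is meager.

Finally, conjugacy is an $F_\sigma$ equivalence relation on $\cD^3_\infty$ with meager classes. By the theorems of Kuratowski--Ulam and Mycielski \cite[8.41 and 19.1]{Kec}, $\mathcal G$ contains a Cantor set of pairwise nonconjugate groups. Their leaves are $2^{\aleph_0}$ distinct dense path components.
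\end{proof}

\end{document}
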